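\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\TT}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\NN}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\pd}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\sech}{\operatorname{sech}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{lemma}{Lemma}
\newtheorem{kor}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}

\begin{document}

\title{On the mKdV hierarchy at the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q53, 37K10}
\keywords{mKdV hierarchy -- Cauchy problem -- global well-posedness -- critical regularity -- functions of bounded type}

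\begin{abstract}
The focusing and the defocusing mKdV hierarchy are considered on the line with real valued data. Each of their equations is shown to be globally well-posed in $H^s(\R)$ for $s\ge-\frac12$, in the sense that the smooth flow has a unique continuous extension. The scaling critical endpoint is new even for mKdV itself. Counterexamples show that the range of $s$ is optimal for both signs. Global solutions, depending continuously on the data, are also obtained for data in the critical Fourier--Lebesgue spaces $\widehat H^r_{-1/r'}$, $1<r\le2$, for all data in $L^1$, for small data with bounded Fourier transform and, in the defocusing case, for all finite measures. The proof uses neither dispersive estimates nor approximating flows. It rests on a Liouville type argument for the transfer matrices of the Lax pair.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: The hierarchy and its linear problem}

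This paper deals with the Cauchy problem for the modified Korteweg--de Vries (mKdV) hierarchy at the regularity dictated by scaling. We begin with the classical facts that will be needed. Data and solutions are always real valued, and $\mu=1$ (defocusing case) or $\mu=-1$ (focusing case). The recursion
\begin{equation}\label{rec}
G_0=v,\qquad \pd_xE_k=v\,\pd_xG_k,\qquad G_{k+1}=\pd_x^2G_k-4\mu vE_k
\end{equation}
defines polynomials $G_k$, $E_k$ in $v$ and its derivatives, without constant terms, see \cite{O}. The $j$th equation of the hierarchy, $j\ge1$, is
\begin{equation}\label{eq}
\pd_tv=(-1)^j\pd_xG_j(v).
\end{equation}
For $j=1$ this is $\pd_tv+\pd_x^3v=6\mu v^2\pd_xv$, and for $j=2$ it reads
$$\pd_tv-\pd_x^5v+\pd_x\big(10\mu(v^2\pd_x^2v+v(\pd_xv)^2)-6v^5\big)=0.$$
With $\mu=1$ these are the equations studied by Gr\"unrock \cite{G}. His local theory \cite[Theorem 1]{G} applies to both signs. Together with the polynomial conservation laws it gives, for each $v_0\in H^\infty=\bigcap_sH^s(\R)$, a unique global solution $v\in C^1(\R,H^\infty)$, cf. \cite[Corollary 1]{G}. We call such data and solutions \emph{smooth} and write $v(t)=\Phi_tv_0$. Equation \eqref{eq} is invariant under $v\mapsto\lambda v(\lambda x,\lambda^{2j+1}t)$, so the critical Sobolev index is $-\frac12$ for every $j$.

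\medskip

To describe the Lax pair \cite{AKNS} we set
$$D=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\ \mu&0\end{pmatrix},\qquad\text{so that}\quad DJ=-JD,\quad J^2=\mu I.$$
For a complex parameter $\ka$ let $U=\ka D+vJ$, $\omega(\ka)=\frac12(-1)^j(2\ka)^{2j+1}$, and
$$V=\omega D+(-1)^j\Big(G_jJ+\sum_{k=0}^{j-1}(2\ka)^{2(j-k)-1}\big(2\ka G_kJ+(\pd_xG_k)DJ-2\mu E_kD\big)\Big).$$
If $V$ is written as $V_1D+V_2J+V_3DJ$, the compatibility conditions of
\begin{equation}\label{lax}
\pd_x\psi=U\psi,\qquad\pd_t\psi=V\psi
\end{equation}
are $\pd_xV_1=-2\mu vV_3$, $\pd_xV_3=2\ka V_2-2vV_1$ and $\pd_tv=\pd_xV_2-2\ka V_3$. The first two hold by \eqref{rec}, and the third is \eqref{eq}. Both $U$ and $V$ are traceless polynomials in $\ka$, and
\begin{equation}\label{sym}
U(-\ka)=J^{-1}U(\ka)J,\qquad V(-\ka)=J^{-1}V(\ka)J.
\end{equation}

Let $v\in H^\infty$ and $\ka\in\HH=\{\Re\ka>0\}$. The first equation in \eqref{lax} has unique solutions $e^{\ka x}m^-$ and $e^{-\ka x}m^+$ with $m^-\to e_1$ as $x\to-\infty$ and $m^+\to e_2$ as $x\to+\infty$. The Jost function $m^-$ is found from the Volterra system
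$$m_1^-(x)=1+\int_{-\infty}^xvm_2^-\,dy,\qquad m_2^-(x)=\mu\int_{-\infty}^xe^{-2\ka(x-y)}vm_1^-\,dy,$$
whose Neumann series converges for every $v\in L^2$. It shows that $m_1^-\in L^\infty$ and $m_2^-\in H^1$, with holomorphic dependence on $\ka$ and differentiable dependence on $v\in L^2$. With $\check v(x)=v(-x)$ we have
\begin{equation}\label{refl}
m^+(x;v)=-\mu DJ\,m^-(-x;\check v).
\end{equation}
The determinant of the Jost matrix $M=(m^-,m^+)$ is
$$a(\ka;v)=\det M=\lim_{x\to+\infty}m_1^-=\lim_{x\to-\infty}m_2^+=a(\ka;\check v).$$
If $v$ is a smooth solution, then $(\pd_t-V+\omega)(e^{\ka x}m^-)$ solves the first equation in \eqref{lax} and is $o(e^{\ka x})$ as $x\to-\infty$. Hence it vanishes. Arguing similarly for $m^+$ we see that
\begin{equation}\label{evol}
M(x,\ka;v(t))\,e^{(\ka x+\omega(\ka)t)D}\quad\text{solves both equations in \eqref{lax}.}
\end{equation}
In particular $a(\ka;v(t))$ does not depend on $t$.

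\section{Statement of results}

\subsection{Data in Sobolev and Besov spaces}

We use the unitary Fourier transform. Let $I_0=\{|\xi|<1\}$, $I_k=\{2^{k-1}\le|\xi|<2^k\}$ for $k\ge1$, and
$$c_k(v)=2^{-k/2}\|\widehat v\|_{L^2(I_k)}.$$
The critical Besov space $B^{-1/2}_{2,p}$ is normed by $\|(c_k)\|_{\ell^p}$, so that $B^{-1/2}_{2,2}=H^{-1/2}$. By $b^{-1/2}_{2,\infty}$ we denote the closure of $H^\infty$ in $B^{-1/2}_{2,\infty}$, which is characterized by $c_k\to0$. Our main result is the following.

\begin{theorem}\label{main}
Let $j\ge1$ and $\mu=\pm1$. Let $X$ be one of the spaces
$$H^s(\R),\ \ s\ge-\tfrac12,\qquad B^{-1/2}_{2,p},\ \ 1\le p<\infty,\qquad b^{-1/2}_{2,\infty}.$$
Then the flow of \eqref{eq} extends uniquely from $H^\infty$ to a continuous map $\Phi:\R\times X\to X$. The maps $\Phi_t$ form a group, and the orbits of a compact subset of $X$ are bounded in $X$ uniformly in $t\in\R$.
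\end{theorem}

No smallness is assumed. The lower bound on $s$ cannot be improved for any $j$ and either sign.

\begin{prop}\label{counter}
Let $j\ge1$ and $t>0$.
\begin{enumerate}[a)]
\item If $\mu=1$, there are $u_n\in C_c^\infty(\R)$ which tend to $0$ in $H^s$ for all $s<-\frac12$, while $\Phi_tu_n$ does not tend to $0$ in the sense of distributions.
\item If $\mu=-1$, there are Schwartz functions $u_n$ which converge in $H^s$ for all $s<-\frac12$, while $\Phi_tu_n$ converges in none of these spaces.
\end{enumerate}
\end{prop}

The closest earlier results are these.
\begin{itemize}
\item Gr\"unrock \cite[Theorem 1]{G} proved local well-posedness of \eqref{eq} in the spaces $\widehat H^r_s$ with norm $\|\langle\xi\rangle^s\widehat v\|_{L^{r'}}$, for $1<r\le2$ and $s\ge\frac{2j-1}{2r'}$. On the Sobolev scale this means $s\ge\frac{2j-1}4$. The case $j=1$ goes back to \cite{GV}, and the Sobolev result for $j=2$ to Kwon \cite{Kw}. Adams \cite{Ad} developed the analogous theory for the even order equations in the NLS hierarchy.
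\item For $j=1$, Harrop-Griffiths, Killip, and Vi\c san \cite{HKV} obtained global well-posedness in $H^s$ for $s>-\frac12$, in the same sense as in Theorem \ref{main}. They combined local smoothing with the method of commuting flows from \cite{KV}; see also \cite{Fo}. For complex valued solutions they proved norm inflation at $s=-\frac12$. For real focusing solutions they found a weaker form of ill-posedness at $s=-\frac12$, namely rapid growth of the norm for data in a bounded set. This is compatible with Theorem \ref{main}, whose bounds are uniform on compact sets only.
\item Klaus, Koch, and Liu \cite{KKL} treated the whole KdV hierarchy in $H^{-1}$ by way of the Gardner hierarchy in $L^2$. On the mKdV scale this corresponds to the defocusing sign and $s=0$.
\item For $j=1$, part b) of Proposition \ref{counter} is due to Birnir, Ponce, and Svanstedt \cite{BPS}, and we reuse their example. Whether the threshold $-\frac12$ is optimal for the real defocusing equation is listed as open, for $j=1$, in \cite{Ou}.
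\end{itemize}
To our knowledge Theorem \ref{main} is the first well-posedness result at negative regularity for $j\ge2$, and the first in $H^{-1/2}$ for any $j$.

\subsection{Measures and data with bounded Fourier transform}

For the space $\widehat{L^1}=\widehat H^1_0$ and its subspaces, such as $L^1$ and the finite measures, the Cauchy problem was left open in \cite{G}, even for small data. In order to cover such data we introduce, for $\ka>0$ and $v\in H^{-1}$,
$$R_\ka=(\tfrac12\pd_x+\ka)^{-1},\qquad g_\ka=R_\ka v,$$
and the two quantities
$$\alpha(\ka;v)=\ka\|g_\ka\|_{L^2}^2=\int\frac{4\ka|\widehat v(\xi)|^2}{4\ka^2+\xi^2}\,d\xi,\qquad\beta(\ka;v)=\ka\int(\cosh g_\ka-1)\,dx.$$
Both are unchanged if $(\ka,v)$ is replaced by $(\lambda\ka,\lambda v(\lambda\,\cdot))$. We have $\alpha\le2\beta$ and
\begin{equation}\label{besov}
c_k(v)^2\ls\alpha(2^k;v)\ls\sum_{l\ge0}2^{-|k-l|}c_l(v)^2.
\end{equation}
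Let $\e_0>0$ be the absolute constant fixed in Section \ref{flow}. A set $\K\subset H^{-1}$ is called \emph{admissible} if, for some $\ka_0>0$, one of the following conditions holds:
\begin{enumerate}[(i)]
\item $\alpha(\ka;v)\le\e_0$ for all $v\in\K$ and $\ka\ge\ka_0$;
\item $\mu=1$ and $\sup\{\beta(\ka;v):v\in\K,\ \ka\ge\ka_0\}<\infty$.
\end{enumerate}

\begin{theorem}\label{critical}
Let $j\ge1$ and $\mu=\pm1$. The flow of \eqref{eq} has a unique extension to the union of all admissible sets such that $\Phi:\R\times\K\to H^{-1}$ is continuous, with respect to the $H^{-1}$-norm, for every admissible $\K$. This map is also continuous if $\K$ and $H^{-1}$ carry the weak topology. For $v_0\in\K$, $t\in\R$ and $\ka\ge\ka_0$ we have
\begin{equation}\label{envelope}
\alpha(\ka;\Phi_tv_0)\ls\alpha(\ka;v_0)\ \text{ in case (i)},\qquad\beta(\ka;\Phi_tv_0)\ls_\K\beta(\ka;v_0)\ \text{ in case (ii)}.
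\end{equation}
\end{theorem}

\begin{kor}\label{cor}
For every $j\ge1$ the solution $v(t)=\Phi_tv_0$ exists globally in each of the following cases.
\begin{enumerate}[a)]
\item $v_0\in\widehat H^r_s$ with $1<r\le2$ and $s\ge-\frac1{r'}$. Then $v\in C(\R,B^{-1/2}_{2,r'})$.
\item $\widehat{v_0}$ is continuous and vanishes at infinity, for instance $v_0\in L^1$. Then $v\in C(\R,b^{-1/2}_{2,\infty})$.
\item $v_0\in\widehat{L^1}$ and $2\pi\|\widehat{v_0}\|_{L^\infty}^2\le\e_0$.
\item $v_0$ is a finite measure. It is arbitrary if $\mu=1$, and its atoms satisfy $\sum_xv_0(\{x\})^2<\e_0$ if $\mu=-1$.
\end{enumerate}
In c) and d), $v$ is bounded in $B^{-1/2}_{2,\infty}$ and belongs to $C(\R,H^\sigma)$ for all $\sigma<-\frac12$. In all cases, norm convergence of the data implies convergence of the solutions in the spaces just named, locally uniformly in $t$.
\end{kor}

At this critical level the earlier results known to us concern $j=1$. They deal with the self-similar solutions emanating from combinations of $\delta$ and $p.v.\frac1x$ \cite{PV,DK}, and with perturbations of them \cite{CCV}.

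For real data in the range of \cite[Theorem 1]{G} our solution continues the local solution constructed there, since both are limits of the same smooth solutions. Some features of that theorem are not reproduced here. We need the integrable coefficients and real data, the dependence on the data is merely continuous, and for $r<2$ we do not claim that $v(t)$ stays in $\widehat H^r_s$. For rough data, uniqueness is understood as in \cite{KV,HKV}: the solution is the unique limit of smooth ones.

\medskip

The proof has two ingredients. The first is a set of scale invariant a priori bounds (Section \ref{jost}). As in \cite{KVZ,KT}, they come from the conservation of $a(\ka)$. For real $v$ and real $\ka$, however, the Riccati equation becomes the $x$-part of Wadati's B\"acklund transformation \cite{W}, which can be handled at the critical regularity. In the defocusing case, the link between $\log a$ and Muckenhoupt type conditions is due to Bessonov and Denisov \cite{BD}.

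The second and main ingredient is that two limits of smooth solutions with the same initial value coincide (Section \ref{rigidity}). We show that the quotient of their transfer matrices is an entire function of $\ka$ in which the factors $e^{\pm\omega t}$ cancel. A theorem of Krein then forces it to be constant. This step is modelled on proofs of the Borg--Marchenko theorem, especially Bennewitz's \cite{Be}; for the use of Weyl functions in uniqueness questions for integrable equations see also \cite{Sa}. Since $\omega$ drops out, the value of $j$ plays no role.

\section{Estimates for the Jost functions}\label{jost}

We write $\|\cdot\|_p$ for the $L^p$-norm. The operator $R_\ka$ is the convolution with $2e^{-2\ka x}\chi_{\{x>0\}}$. Hence
\begin{equation}\label{young}
\|R_\ka\|_{L^p\to L^p}\le\ka^{-1},\quad\|R_\ka\|_{L^1\to L^\infty}\le2,\quad\|R_\ka\|_{L^1\to L^2},\ \|R_\ka\|_{L^2\to L^\infty}\le\ka^{-\frac12}.
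\end{equation}
We shall use the notation
$$[f]=\sup_{y\ne0}|y|^{-\frac12}\|f(\cdot+y)-f\|_2,\qquad\alpha^*(\ka;v)=\sup_{\ka'\ge\ka}\alpha(\ka';v).$$

\begin{lemma}\label{GN}
We have $[g_\ka]^2\le8\alpha^*(\ka;v)$. Moreover there are $c_0,\e_1>0$ such that
\begin{enumerate}[a)]
\item $\int(1-\cos f)\,dx\ge\frac14\|f\|_2^2$ for all real $f\in L^2$ with $[f]\le c_0$,
\item $\beta(\ka;v)\le\alpha(\ka;v)$ whenever $\alpha^*(\ka;v)\le\e_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|y|\ge1/\ka$ we have $|y|^{-1}\|g_\ka(\cdot+y)-g_\ka\|_2^2\le4\alpha(\ka)$. For $|y|=1/\ka'$ with $\ka'\ge\ka$ the same expression is at most $8\alpha(\ka')$, by Plancherel's theorem and
$$\xi^{-2}|e^{iy\xi}-1|^2\le\min(4\xi^{-2},y^2)\le8(4\ka'^2+\xi^2)^{-1}.$$
This proves the first claim. Next let $f_k$, $k\in\Z$, be the part of $f$ with frequencies $2^k\le|\xi|<2^{k+1}$. Testing $[f]$ with $y=2^{-k}$ and using Bernstein's inequality we get
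$$\|f_k\|_p\ls2^{k(\frac12-\frac1p)}\min(\|f\|_2,2^{-\frac k2}[f]).$$
Summation over $k$ gives, with an absolute constant $C$,
$$\|f\|_p^p\le(Cp)^p[f]^{p-2}\|f\|_2^2,\qquad p\ge4.$$
Now a) follows from $1-\cos f\ge\frac12f^2-\frac1{24}f^4$, and b) from the power series of $\cosh$.
\end{proof}

\subsection{The Riccati equation}

Put $S=\sinh$, $W=\cosh-1$ if $\mu=1$, and $S=\sin$, $W=1-\cos$ if $\mu=-1$. Then $e^{\phi J}=(1+\mu W(\phi))I+S(\phi)J$. For real $\ka>0$, the ansatz $m^-=\rho\,e^{\phi J/2}e_1$ turns the first equation in \eqref{lax} into $\rho'=\mu\ka W(\phi)\rho$ and
\begin{equation}\label{ric}
\tfrac12\phi'+\ka S(\phi)=v.
\end{equation}
So if $v$ is smooth and $\phi\in H^1$ is a real solution of \eqref{ric}, then
\begin{equation}\label{pruefer}
m^-=\exp\Big(\mu\ka\int_{-\infty}^xW(\phi)\,dy\Big)e^{\phi J/2}e_1,\qquad A:=\ka\int W(\phi)\,dx=\mu\log a(\ka).
\end{equation}
In particular $A=A(\ka;v)$ is conserved. In terms of $h=\phi-g_\ka$, equation \eqref{ric} reads
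\begin{equation}\label{h}
\tfrac12h'=\ka(g_\ka-S(\phi)),\qquad\text{or}\qquad h=\ka R_\ka(\phi-S(\phi)).
\end{equation}
For all $\ka\in\HH$ one has $\pd_x(|m_1^-|^2-\mu|m_2^-|^2)=4\mu\Re\ka\,|m_2^-|^2$, and therefore
\begin{equation}\label{form}
|m_1^-|^2-|m_2^-|^2\ge1\ \text{ if }\mu=1,\qquad|m_1^-|^2+|m_2^-|^2\le1\ \text{ if }\mu=-1.
\end{equation}

\begin{lemma}\label{defoc}
Let $\mu=1$, $v\in H^\infty$ and $\ka>0$. Then \eqref{ric} has a solution $\phi\in H^1$. It satisfies $\|h\|_\infty\le2A$, $\ka^{1/2}\|h\|_2\le A$, and pointwise
\begin{equation}\label{local}
\tfrac1{2\ka}(h^2)'+W(\phi)\le2W(g_\ka).
\end{equation}
Moreover $A\le2\beta$ and $\beta\le C(A)A$ with a nondecreasing function $C(\cdot)$.
\end{lemma}

\begin{proof}
By \eqref{form} we can write $m^-=\rho\,e^{\phi J/2}e_1$ with $\rho\ge1$. Since $m_2^-\in H^1$, we have $\phi\in L^2\cap L^\infty$, and then $\phi\in H^1$ by \eqref{ric}. The bounds for $h$ follow from \eqref{h}, \eqref{young} and $|\phi-\sinh\phi|\le W(\phi)$.

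By \eqref{h}, $\frac1{4\ka}(h^2)'=hg_\ka-h\sinh\phi$. Here $hg_\ka\le\frac14\phi^2\le\frac12W(\phi)$, and $-h\sinh\phi\le W(g_\ka)-W(\phi)$ by convexity. This is \eqref{local}, and integration gives $A\le2\beta$. Finally,
\begin{equation}\label{Wsum}
W(x+y)\le C_L(W(x)+y^2)\qquad\text{for }|y|\le L.
\end{equation}
Applied to $g_\ka=\phi-h$ this yields the last assertion.
\end{proof}

\begin{lemma}\label{foc}
Let $\mu=-1$, $v\in H^{-1}$ and $\alpha=\alpha(\ka;v)\le\frac1{16}$. Then \eqref{ric} has exactly one solution with $\ka\|\phi\|_2^2\le\frac14$. It depends continuously on $v$ as an element of $L^2$, and it satisfies $\|h\|_\infty\le4\alpha$, $\ka^{1/2}\|h\|_2\le2\alpha$ and $A\le2\alpha$. If $\e_1\le\frac1{16}$ is chosen small enough, then $\alpha^*(\ka;v)\le\e_1$ implies $[\phi]\le\frac12c_0$ and $\alpha\le16A$.
\end{lemma}

\begin{proof}
Let $N(f)=\ka^{1/2}\|f\|_2$, so that $N(g_\ka)=\sqrt\alpha$ and $N(\ka R_\ka f)\le\ka\|f\|_1$. We have
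$$|(x-\sin x)-(y-\sin y)|\le\tfrac12(|x|+|y|)|x-y|.$$
Hence $\phi\mapsto g_\ka+\ka R_\ka(\phi-\sin\phi)$ maps the ball $N(\phi)\le\frac12$ into itself with Lipschitz constant $\frac12$. The fixed point obeys $N(\phi)\le2\sqrt\alpha$, which gives the bounds for $h$ and $A$.

From \eqref{h} we get $\|h'\|_2\le6\sqrt{\ka\alpha}$, and thus $[h]^2\le2\|h\|_2\|h'\|_2\ls\alpha$. So $[\phi]^2\ls\alpha^*$. If $\alpha^*$ is small, part a) of Lemma \ref{GN} gives $A\ge\frac14N(\phi)^2\ge\frac14(\sqrt\alpha-2\alpha)^2\ge\frac1{16}\alpha$.
\end{proof}

For smooth $v$ this solution lies in $H^1$, so \eqref{pruefer} applies. From now on $\e_1$ is fixed. We set $\gamma=\beta$ if $\mu=1$, $\gamma=\alpha$ if $\mu=-1$, and
$$\K_K=\{v\in H^{-1}:\gamma(\ka;v)\le K\text{ for all }\ka\ge1\}.$$
\emph{If $\mu=-1$, we always assume $K\le\e_1$.} Constants may depend on $K$.

\begin{kor}\label{apriori}
Let $v_0\in\K_K$ be smooth, with $K\le\e_1/64$ if $\mu=-1$. Then
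$$\gamma(\ka;\Phi_tv_0)\le C_K\gamma(\ka;v_0),\qquad t\in\R,\quad\ka\ge1,$$
where $C_K=32$ if $\mu=-1$.
\end{kor}

\begin{proof}
For $\mu=1$ this follows from Lemma \ref{defoc} and the conservation of $A$. For $\mu=-1$, Lemma \ref{foc} gives the estimate at every time for which $\alpha^*(1;\Phi_tv_0)\le\e_1$. At such a time we therefore even have $\alpha^*(1;\Phi_tv_0)\le\e_1/2$. The norm $\alpha^*(1;\cdot)^{1/2}$ is dominated by the $L^2$-norm, so it is continuous along the solution. Hence the condition holds for all $t$.
\end{proof}

\subsection{Compactness}

The functionals $\gamma(\ka;\cdot)$ are convex, translation invariant and lower semicontinuous on $H^{-1}$. So $\K_K$ is weakly compact in $H^{-1}$. Moreover the convolutions of $v\in\K_K$ with a Gaussian approximate identity are smooth elements of $\K_K$, do not increase $\gamma$, and converge to $v$. We refer to them as the \emph{mollifications} of $v$. We abbreviate $g=g_1=R_1v$ and note that $\|g\|_2\sim\|v\|_{H^{-1}}$. For $\ka\ge1$ let
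\begin{equation}\label{b}
b=b(x,\ka;v)=g-g_\ka=(\ka-1)R_\ka g.
\end{equation}

\begin{lemma}\label{compact}
Let $v_n\wto v$ in $\K_K$ and $g_n=R_1v_n$. Then $g_n\to g$ in $L^2_{loc}$ and $e^{\pm g_nJ}\to e^{\pm gJ}$ in $L^1_{loc}$. If $\mu=1$ and $v_n\to v$ strongly, then $W(g_n)\to W(g)$ in $L^1$.
\end{lemma}

\begin{proof}
By Lemma \ref{GN}, $[g_n]$ is bounded. This gives the convergence in $L^2_{loc}$ and settles the case $\mu=-1$. For $\mu=1$ the remaining claims follow from Vitali's theorem once we have shown that
\begin{equation}\label{ui}
\lim_{L\to\infty}\ \sup_{v\in\K_K}\int_{\{|g|>L\}}W(g)\,dx=0.
\end{equation}
Let $I$ be an interval of length $1/\ka\le1$. Since $\frac12b'=\ka g_\ka-g$ and $\alpha\le2K$, the oscillation of $b$ on $I$ is at most $4\sqrt{2K}$. The averages of $e^{\pm g_\ka}$ over $I$ are at most $2(1+K)$. Consequently
$$\frac1{|I|^2}\int_Ie^g\,dx\int_Ie^{-g}\,dx\le C\qquad\text{whenever }|I|\le1.$$
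This is the Muckenhoupt condition $A_2$. The reverse H\"older inequality \cite{CF} now provides $p=p(K)>1$ such that $\int_Ie^{\pm pg}\ls(\int_Ie^{\pm g})^p\ls1$ for all unit intervals $I$.

The kernel of $\ka R_\ka$ is a probability density. So by \eqref{b} and Jensen's inequality
$$e^{p|b|}\le\ka R_\ka e^{p|g|}\le C\ka.$$
On the set where $|g|>L:=1+\frac1p\log(C\ka)$ we thus have $|g_\ka|\ge1$ and $W(g)\ls\ka^{1/p}W(g_\ka)$. The integral in \eqref{ui} is therefore $O(\ka^{\frac1p-1})$, and it remains to let $\ka\to\infty$.
\end{proof}

\begin{lemma}\label{RR}
The functional $A(1;\cdot)$ extends from the smooth elements of $\K_K$ to a functional $\A$ on $\K_K$ with the following property. If $v_n\in\K_K$ are smooth and $v_n\wto v$, then $\A(v)\le\liminf\A(v_n)$, and $\A(v_n)\to\A(v)$ holds if and only if $v_n\to v$ strongly in $H^{-1}$.
\end{lemma}

\begin{proof}
Here $\ka=1$. All assertions may be checked along subsequences. The functions $h_n=\phi_n-g_n$ are bounded in $L^2\cap L^\infty$. Their derivatives are locally uniformly integrable by \eqref{h} and Lemma \ref{compact}. So we may assume that $h_n\to h$ locally uniformly and $\phi_n\to\phi=g+h$ almost everywhere. Then $\phi\in L^2$ solves \eqref{ric}, and $h$ is locally absolutely continuous.

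This limit depends only on $v$. For $\mu=-1$ this is part of Lemma \ref{foc}. For $\mu=1$ the difference $d\in L^2$ of two such solutions satisfies $(d^2)'\le0$, so it vanishes. We define $\A(v)=\int W(\phi)$. The inequality is then Fatou's lemma.

Assume that $v_n\to v$ strongly. If $\mu=-1$, then $\phi_n\to\phi$ in $L^2$, and $\A(v_n)\to\A(v)$ follows. If $\mu=1$, then $W(\phi_n)\to W(\phi)$ in $L^1_{loc}$ by \eqref{Wsum} and Lemma \ref{compact}. Integration of \eqref{local} gives
$$\limsup_{n\to\infty}\int_{|x|>y}W(\phi_n)\,dx\le2\int_{|x|>y}W(g)\,dx+\tfrac12h(y)^2.$$
The right side tends to zero along a sequence $y\to\infty$. So again $\A(v_n)\to\A(v)$.

Conversely, assume that $\A(v_n)\to\A(v)$. Then $W(\phi_n)\to W(\phi)$ in $L^1$ by Scheff\'e's lemma. We claim that $\phi_n\to\phi$ in $L^2$. For $\mu=1$ this follows from $\phi_n^2\le2W(\phi_n)$. For $\mu=-1$ we have $W(\phi_n-\phi)\le2W(\phi_n)+2W(\phi)$, hence $\int W(\phi_n-\phi)\to0$. As $[\phi_n-\phi]\le c_0$, part a) of Lemma \ref{GN} gives the claim. Now $|\phi_n-S(\phi_n)|\le W(\phi_n)+\phi_n^2$, so $\phi_n-S(\phi_n)$ converges in $L^1$. By \eqref{h} and \eqref{young} we conclude that $g_n\to g$ in $L^2$.
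\end{proof}

\subsection{The gauged Jost matrix}

For rough $v$ the matrix $M$ need not have pointwise values. We therefore work with
$$\M(x,\ka;v)=e^{-g(x)J/2}M(x,\ka;v).$$
Since $v-\frac12g'=g$, the matrix $\M e^{\ka xD}$ solves
\begin{equation}\label{gauged}
\pd_x\Psi=\U\Psi,\qquad\U=\ka e^{-gJ}D+gJ.
\end{equation}
The coefficient $\U$ is traceless, and it is locally integrable for every $v\in\K_K$.

A meromorphic function on a half plane is of \emph{bounded type} if it is a quotient of two bounded holomorphic functions. Let $\NN(C)$ be the set of all $f=f_1/f_2$ with $f_1,f_2$ holomorphic on $\HH$, $|f_1|,|f_2|\le1$ and $|f_2(1)|\ge1/C$. Sums and products of such functions lie in $\NN(2C^2)$. By Montel's theorem, locally uniform limits of holomorphic functions in $\NN(C)$ lie in $\NN(C)$. We map $\HH$ onto the unit disc by $\ka\mapsto\frac{\ka-1}{\ka+1}$ and use the subharmonicity of $\log|f_2|$. This gives the area estimate
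\begin{equation}\label{area}
\iint_\HH\frac{\log^+|f(\ka)|}{|1+\ka|^4}\le\frac\pi4\log C,\qquad f\in\NN(C).
\end{equation}

\begin{lemma}\label{matrix}
The following holds uniformly for smooth $v\in\K_K$ and $x\in\R$.
\begin{enumerate}[a)]
\item For real $\ka\ge1$ the matrix $e^{bJ/2}\M$ and its inverse are bounded by a constant.
\item The entries of $\M(x,\cdot)$ and of $\M(x,\cdot)^{-1}$ belong to some $\NN(C)$, and $\M(x,\cdot)$ is locally bounded on $\HH$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) We have $e^{bJ/2}\M=e^{-g_\ka J/2}M$. Its determinant is $e^{\mu A}$, where $0\le A\le2K$. By \eqref{pruefer} its first column is $\rho\,e^{hJ/2}e_1$, with $|\log\rho|\le A$ and $h$ bounded.

Since $\check v$ has the same $a$ and $\alpha$ as $v$, Lemmas \ref{defoc} and \ref{foc} give the same bounds for the functions $\check\rho$, $\check h$ belonging to $\check v$. By \eqref{refl} the second column is $\check\rho(-x)e^{\eta J/2}e_2$, where
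$$\eta=(\tfrac12\pd_x-\ka)^{-1}v-g_\ka-\check h(-\,\cdot)=2\ka(\tfrac12\pd_x-\ka)^{-1}g_\ka-\check h(-\,\cdot).$$
The first term on the right is bounded by $2\sqrt\alpha$, so $\eta$ is bounded too.

b) The real gauge factor preserves the form $|z_1|^2-\mu|z_2|^2$. We use \eqref{form} and \eqref{refl}. If $\mu=-1$, the entries of $\M$ and $a$ are bounded by $1$, and $a(1)\ge e^{-2K}$. If $\mu=1$, then $|a|\ge1$ and
$$|\M_{11}|^2\ge1+|\M_{21}|^2,\qquad|\M_{22}|^2\ge1+|\M_{12}|^2.$$
So $\M_{ik}$ is the quotient of $\M_{ik}/\M_{kk}$ and $1/\M_{kk}$, which are both bounded by $1$. Moreover $|\M_{kk}(x,1)|\ls1$ by a), because $b(x,1)=0$. Harnack's inequality for $\log|\M_{kk}|\ge0$ gives the local bound. In both cases $1/a$ and the entries of $\M$ lie in some $\NN(C)$, and hence so do the entries of $\M^{-1}$.
\end{proof}

\section{Uniqueness of weak limits}\label{rigidity}

We shall apply the following theorem of Krein \cite{Kr}, see also \cite[Chapter 6]{RR}. \emph{If an entire function $f\not\equiv0$ is of bounded type in $\HH$ and in $-\HH$, then it is of exponential type, and its type equals} $\max_\pm\limsup_{\ka\to+\infty}\ka^{-1}\log|f(\pm\ka)|$. If $f$ is in addition bounded on the real axis, its type is zero, and then $f$ is constant by the Phragm\'en--Lindel\"of principle.

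\begin{prop}\label{unique}
Let $u_n,\tilde u_n$ be smooth and $t_n,\tilde t_n\to t$. Assume that $u_n$, $\tilde u_n$, $w_n=\Phi_{t_n}u_n$ and $\tilde w_n=\Phi_{\tilde t_n}\tilde u_n$ all belong to $\K_K$, and that
$$u_n\wto u,\qquad\tilde u_n\wto u,\qquad w_n\wto w,\qquad\tilde w_n\wto\tilde w.$$
Then $w=\tilde w$.
\end{prop}

\begin{proof}
We pass to subsequences without further mention.

\medskip

1. \emph{Limits of the Jost matrices.} Let $v_n\wto v$ be any of the four sequences. By Lemma \ref{compact} the coefficients in \eqref{gauged} converge in $L^1_{loc}$. So the fundamental matrices normalized at $x=0$ converge locally uniformly in $(x,\ka)$. By Lemma \ref{matrix} we may assume that $\M(0,\cdot\,;v_n)$ converges locally uniformly on $\HH$. Then $\M(x,\cdot\,;v_n)$ converges for every $x$.

The limit, multiplied by $e^{\ka xD}$, solves \eqref{gauged} with potential $v$. By \eqref{b} we have $b(x,\ka;v_n)\to b(x,\ka;v)$ for all $x$ and $\ka\ge1$. So the limit inherits part a) of Lemma \ref{matrix}. Its entries, and those of its inverse, are of bounded type. We denote the limits belonging to $u_n,\tilde u_n,w_n,\tilde w_n$ by $\M^0,\tilde\M^0,\M^1,\tilde\M^1$.

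Fix a real $\ka\ge1$. Since $b(\cdot,\ka;u)\in L^\infty$, the matrices $\M^0$ and $\tilde\M^0$ are bounded in $x$. The first columns of $\M^0e^{\ka xD}$ and $\tilde\M^0e^{\ka xD}$ solve the same traceless system. Their Wronskian is constant and $O(e^{2\ka x})$, hence zero. The second columns are proportional for the same reason. Therefore
$$\Delta(\ka)=\M^0(0,\ka)^{-1}\tilde\M^0(0,\ka)$$
is diagonal for $\ka\ge1$, and by analytic continuation on all of $\HH$. Its entries are of bounded type. It is bounded on $[1,\infty)$ by part a) of Lemma \ref{matrix}, because the factor $e^{b(0,\ka;u)J/2}$ is the same for both matrices.

\medskip

2. \emph{Limits of the transfer matrices.} Let $T_n(x,t,\ka)$ be the matrix solution of \eqref{lax} for the potential $\Phi_tu_n$, with $T_n(0,0,\ka)=I$. Put
$$\TT_n(x,\ka)=e^{-(R_1w_n)(x)J/2}\,T_n(x,t_n,\ka)\,e^{(R_1u_n)(0)J/2}.$$
This matrix is entire in $\ka$, has determinant $1$, and solves \eqref{gauged} with potential $w_n$. By \eqref{sym} and \eqref{evol},
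\begin{gather}
\TT_n(x,-\ka)=J^{-1}\TT_n(x,\ka)J,\label{symT}\\
\TT_n(x,\ka)=\M(x,\ka;w_n)\,e^{(\ka x+\omega(\ka)t_n)D}\,\M(0,\ka;u_n)^{-1},\qquad\ka\in\HH.\label{fact}
\end{gather}
By \eqref{fact}, Lemma \ref{matrix} and \eqref{area}, the functions $\log^+\|\TT_n(0,\cdot)\|$ are bounded in $L^1$ of every bounded subset of $\HH$. By \eqref{symT} they are then bounded in $L^1_{loc}$ of the whole plane. They are subharmonic, so they are locally uniformly bounded, also across the imaginary axis.

Hence $\TT_n(0,\cdot)$ converges to an entire function. As in step 1, $\TT_n(x,\cdot)\to\TT(x,\cdot)$ for all $x$. The limit solves \eqref{gauged} with potential $w$, has determinant $1$, and satisfies \eqref{symT} and
$$\TT(x,\ka)=\M^1(x,\ka)\,e^{(\ka x+\omega(\ka)t)D}\,\M^0(0,\ka)^{-1}.$$
In the same way we obtain $\tilde\TT$.

\medskip

3. \emph{The Liouville argument.} Let $F=\TT\tilde\TT^{-1}$. This matrix is entire in $\ka$ and satisfies \eqref{symT}. Since $\Delta$ is diagonal, the exponential factors cancel:
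$$F(x,\ka)=\M^1(x,\ka)\,\Delta(\ka)\,\tilde\M^1(x,\ka)^{-1},\qquad\ka\in\HH.$$
So the entries of $F(x,\cdot)$ are of bounded type in $\HH$, and by symmetry in $-\HH$. For real $\ka\ge1$ we have
$$\|F(x,\ka)\|\ls\exp\big(\tfrac12|b(x,\ka;w)|+\tfrac12|b(x,\ka;\tilde w)|\big).$$
Write $g=R_1w$ and $\tilde g=R_1\tilde w$. By \eqref{b} the exponent is controlled, uniformly in $\ka$, by the Hardy--Littlewood maximal functions of $g,\tilde g\in L^2$ at $x$. Thus for almost every $x$ the function $F(x,\cdot)$ is bounded on the real axis, and by Krein's theorem it is constant. By continuity, $F=F(x)$ is independent of $\ka$ for every $x$.

\medskip

4. \emph{Conclusion.} By \eqref{symT}, $F$ commutes with $J$, so it is a linear combination of $I$ and $J$. As $\det F=1$, it follows that $DFD=F^{-1}$. We compare the coefficients of $\ka^0$ and $\ka^1$ in $F'=\U F-F\tilde\U$. With $d=g-\tilde g$ this gives, almost everywhere,
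$$F'=d\,JF,\qquad e^{-gJ}DF=Fe^{-\tilde gJ}D.$$
The first identity implies $F(x)^2=\exp(2J\int_0^xd)F(0)^2$, and the second $F^2=e^{-dJ}$. Hence $e^{qJ}$ is almost everywhere constant, where
$$q(x)=d(x)+2\int_0^xd(y)\,dy,\qquad\tfrac12q'=w-\tilde w.$$
If $\mu=1$, then $q$ is constant and we are done. If $\mu=-1$, then $q$ takes its values in a coset of $2\pi\Z$. Therefore
$$2\pi\|q(\cdot+y)-q\|_1\le\|q(\cdot+y)-q\|_2^2\le\big([d]\,|y|^{\frac12}+2|y|\,\|d\|_2\big)^2.$$
Dividing by $|y|$ and letting $y\to0$, we see that $q$ has total variation at most $[d]^2/2\pi$. By Lemma \ref{GN}, $[d]^2\le32\e_1\le2$. So the variation is less than $2\pi$, and $q$ is constant in this case too.
\end{proof}

\section{Construction of the flow}\label{flow}

\subsection{Admissible sets}

We fix $\e_0=2^{-11}\e_1$.

\begin{proof}[Proof of Theorem \ref{critical}]
By scaling we may assume $\ka_0=1$. By part b) of Lemma \ref{GN}, condition (i) implies (ii) if $\mu=1$. So it suffices to consider $\K=\K_K$, with $K=\e_0$ if $\mu=-1$. The smooth orbits starting in $\K_K$ stay in $\K_{K'}$, where $K'=C_KK\ge K$. By the choice of $\e_0$, Corollary \ref{apriori} applies to $\K_{K'}$ as well.

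Let $u\in\K_{K'}$ and $t\in\R$. Take smooth $u_n\in\K_{K'}$ with $u_n\wto u$, and $t_n\to t$. By Corollary \ref{apriori} the $\Phi_{t_n}u_n$ lie in a weakly compact set to which Proposition \ref{unique} applies. So they converge weakly, and the limit depends only on $(t,u)$. We call it $\Phi_tu$. The weak topology is metrizable on bounded sets, so a diagonal argument shows that $\Phi$ is weakly continuous on $\R\times\K_{K'}$.

In particular $\Phi_tu$ is the limit of the solutions with mollified data. This gives the uniqueness of the extension and its independence of $\K$. By lower semicontinuity, the estimate of Corollary \ref{apriori} persists, and \eqref{envelope} follows. (For $\mu=1$ in case (i) we use $\alpha\le2\beta$ at time $t$ and $\beta\le\alpha$ at time $0$.)

It remains to prove norm continuity. Let $u_n\in\K_K$ be smooth, $u_n\to u$ strongly, and $t_n\to t$. Then $w_n=\Phi_{t_n}u_n\wto w=\Phi_tu$ in $\K_{K'}$. By Lemma \ref{RR} and the conservation of $A$,
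$$\A(w)\le\lim\A(w_n)=\lim\A(u_n)=\A(u).$$
Since $\Phi_{-t_n}w_n=u_n$, weak continuity gives $\Phi_{-t}w=u$. The same argument, applied to the mollifications of $w$ and the time $-t$, now yields $\A(u)\le\A(w)$. Thus $\A(w_n)\to\A(w)$, and $w_n\to w$ strongly by Lemma \ref{RR}. Another diagonal argument removes the smoothness assumption on $u_n$.
\end{proof}

\subsection{Higher regularity}

For $s\ge0$ we need to control the high frequencies beyond \eqref{envelope}. Following the approach of \cite{KVZ,KT}, we subtract the first terms of the asymptotic expansion of $A$. Let
$$Q_k(\ka;v)=\int\frac{\xi^{2k+2}}{4\ka^2+\xi^2}|\widehat v(\xi)|^2\,d\xi.$$

\begin{lemma}\label{high}
Let $(k,\tau,\sigma)$ be $(0,1,0)$ or $(0,2,\frac14)$ or $(k,2,k)$ with an integer $k\ge1$. Let $v$ be a smooth solution with $\sup_t\|v(t)\|_{H^\sigma}\le\Lambda$. Then, with $C=C(k,\Lambda)$,
$$Q_k(\ka;v(t))\le Q_k(\ka;v(0))+C\ka^{-\tau},\qquad t\in\R,\quad\ka\ge C.$$
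\end{lemma}

\begin{proof}
1. $k=0$. We have $\alpha\le\Lambda^2/\ka$ and $\|g_\ka\|_\infty\le\Lambda\ka^{-1/2}$. So $\|\phi\|_\infty$ is small for large $\ka$, by Lemmas \ref{GN}--\ref{foc}. Then \eqref{h} gives $\|\phi\|_4\le2\|g_\ka\|_4$ and $\|h\|_{4/3}\le\|\phi\|_4^3$. Consequently
$$|A-\tfrac12\alpha|\ls\ka\|\phi\|_4^4+\ka\|h\|_{4/3}\|\phi+g_\ka\|_4\ls\ka\|g_\ka\|_4^4\ls\min(\ka^{-2}\|v\|_2^4,\ka^{-3}\|v\|_4^4).$$
Now $\ka\alpha=\|v\|_2^2-Q_0$. Both $A$ and $\|v\|_2$ are conserved, the latter because $v\pd_xG_j=\pd_xE_j$. Since $H^{1/4}\subset L^4$, both cases follow.

\medskip

2. $k\ge1$. The multiplier $P=\ka R_\ka$ has the symbol $(1+\frac{i\xi}{2\ka})^{-1}$, so its norm on the algebra $H^1$ is at most $1$. We solve $\phi=P(v/\ka)+P(\phi-S(\phi))$ by iteration in a small ball of the complexified space $H^1$. This represents $A/\ka$ as a bounded holomorphic function of $v/\ka$, on a ball which does not depend on $\ka$. Hence $A=\frac12\alpha+\sum_{m\ge2}A_m$ with $|A_m|\le\ka(C\Lambda/\ka)^{2m}$ and
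$$A_m=\ka^{1-2m}\int_{\xi_1+\dots+\xi_{2m}=0}\mathfrak s_m(\xi/\ka)\prod_{l=1}^{2m}\widehat v(\xi_l).$$
Here $\mathfrak s_m(\eta)$ is a finite linear combination of products of factors $(1+\frac i2\sum_{l\in I}\eta_l)^{-1}$, so all its derivatives are bounded.

The terms with $m\ge k+2$ add up to $O(\ka^{-2k-3})$. For $2\le m\le k+1$ we replace $\mathfrak s_m$ by its Taylor polynomial of degree $d-1$, where $d=2k+4-2m\le2k$. The two largest frequencies are comparable, so the error is
$$\ls\ka^{1-2m-d}\|v\|_{H^k}^2\|\widehat v\|_1^{2m-2}\ls\ka^{-2k-3}.$$
Expanding also the symbol of $\alpha$, we arrive at
$$A=\sum_{n=1}^{2k+2}I_n(v)\ka^{-n}+(-1)^{k+1}(2\ka)^{-2k-1}Q_k(\ka;v)+O(\ka^{-2k-3}),$$
where the $I_n$ do not depend on $\ka$. For smooth $v$ we have $Q_k=O(\ka^{-2})$. So the $I_n$ are determined by the function $A(\cdot\,;v)$, and hence they are conserved. The claim follows.
\end{proof}

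\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal C$ be a compact subset of $X$, which we enlarge so that it contains the mollifications of its elements. Since $X\subset b^{-1/2}_{2,\infty}$, \eqref{besov} shows that $\alpha(\ka;u)\to0$ as $\ka\to\infty$, uniformly for $u\in\mathcal C$. So $\mathcal C$ satisfies (i). By Theorem \ref{critical}, $\Phi:\R\times\mathcal C\to H^{-1}$ is continuous and bounded. Let $\Pi_L$ be the projection onto the frequencies $|\xi|\ge L$. We claim that
\begin{equation}\label{tail}
\lim_{L\to\infty}\ \sup_{u\in\mathcal C,\ t\in\R}\|\Pi_L\Phi_tu\|_X=0.
\end{equation}
This implies boundedness and continuity with values in $X$. Uniqueness and the group law then follow from the density of $H^\infty$.

\medskip

1. Let $X$ be one of the Besov spaces, or $H^s$ with $-\frac12\le s<0$. For $2^k\ge\ka_0$ we obtain from \eqref{besov} and \eqref{envelope} that
$$c_k(\Phi_tu)\ls\sum_l2^{-|k-l|/2}c_l(u).$$
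The norm of $X$ is equivalent to an $\ell^p$-norm of $(2^{k\theta}c_k)$ with $0\le\theta<\frac12$. So Young's inequality gives \eqref{tail}.

\medskip

2. Let $X=H^s$ with $s\ge0$. By Fatou's lemma it suffices to consider smooth $u\in\mathcal C$. Suppose that Lemma \ref{high} is applicable with a uniform $\Lambda$, and that $s=k+\theta$ with $0\le\theta<\frac\tau2$. Put
$$Q^L(v)=\int\xi^{2k+2}(L+|\xi|)^{2\theta-2}|\widehat v|^2\,d\xi.$$
This is comparable to $Q_k(L;v)$ if $\theta=0$, and to $\int_L^\infty Q_k(\ka;v)\ka^{2\theta-1}d\ka$ if $\theta>0$. Hence, for large $L$,
$$\|\Pi_L\Phi_tu\|_{H^s}^2\ls Q^L(\Phi_tu)\ls Q^L(u)+L^{2\theta-\tau}.$$
The right side tends to zero uniformly on $\mathcal C$, which is \eqref{tail}.

It remains to provide $\Lambda$. The $L^2$-norm is conserved, so the triple $(0,1,0)$ covers $0\le s<\frac12$. In particular we get a uniform bound in $H^{1/4}$ whenever $s\ge\frac14$. Then the triple $(0,2,\frac14)$ covers $\frac12\le s<1$. Finally, if $\tau=2$ and $s\ge k+1$, we multiply the estimate of Lemma \ref{high} by $4\ka^2$ and let $\ka\to\infty$. This yields a uniform bound in $H^{k+1}$. By induction, the triple $(k,2,k)$ is applicable for $k\le s<k+1$.
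\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
H\"older's inequality gives $c_k(v)\ls2^{-k/r'}\|\widehat v\|_{L^{r'}(I_k)}$ for $1\le r\le2$. So a) and b) follow from Theorem \ref{main}.

In c) we have $\alpha(\ka;v_0)\le2\pi\|\widehat{v_0}\|_\infty^2$, so these data form an admissible set.

Let $\nu$ be a measure with total variation $\|\nu\|$. Then $\|R_\ka\nu\|_\infty\le2\|\nu\|$ and $\ka\|R_\ka\nu\|_1\le\|\nu\|$. Hence $\beta(\ka;\nu)\le\|\nu\|\sinh(2\|\nu\|)$, and for $\mu=1$ every bounded set of measures is admissible. For $\mu=-1$ we use
$$\alpha(\ka;\nu)=\iint e^{-2\ka|x-y|}\,d\nu(x)\,d\nu(y)\longrightarrow\sum_x\nu(\{x\})^2\qquad(\ka\to\infty)$$
together with $\alpha(\ka;\nu)\le\|\nu\|^2$. Since $\alpha^{1/2}$ is a norm, each measure allowed in d) has an admissible neighbourhood in the space of measures.

Now Theorem \ref{critical} applies to c) and d). The bound in $B^{-1/2}_{2,\infty}$ comes from \eqref{envelope} and \eqref{besov}. It upgrades continuity in $H^{-1}$ to continuity in $H^\sigma$, $\sigma<-\frac12$.
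\end{proof}

\section{Two counterexamples -- proof of Proposition \ref{counter}}

\subsection{The focusing case}

For $v=\sech x$ and $\mu=-1$ we have $G_1=v''+2v^3=v$, and so $G_k=v$ for all $k$ by \eqref{rec}. Thus
$$v_n(x,t)=n\sech\big(n(x+(-1)^jn^{2j}t)\big)$$
solves \eqref{eq}. For $s<-\frac12$ the data converge to $\pi\delta$ in $H^s$. For $t\ne0$ the functions $v_n(t)$ tend to zero in the sense of distributions, while $\|v_n(t)\|_{H^s}\to\pi\|\delta\|_{H^s}$. This proves part b). It also shows that for $\mu=-1$ the $H^{-1}$-continuity in Theorem \ref{critical} fails on large bounded sets of measures.

\subsection{The defocusing case}

Here we construct thin barriers which tend to zero in $H^s$ but remain partially reflecting. We rely on the classical inverse scattering formula for Schwartz data $u$ and $\mu=1$, see \cite{AKNS} and \cite[Part I]{FT}, which in our notation is the following. For $\ka\in i\R$ the reflection coefficient $\Gamma$ is defined by
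$$e^{\ka x}m^-(x,\ka;u)=a(\ka)\big(e^{\ka x}e_1+\Gamma(\ka)e^{-\ka x}e_2\big)+o(1),\qquad x\to+\infty.$$
Set
$$B(y)=\frac1{2\pi i}\int_{i\R}\Gamma(\ka)e^{-\ka y-2\omega(\ka)t}\,d\ka,\qquad\mathcal B_xf(y)=\int_x^\infty B(y+z)f(z)\,dz.$$
Then
\begin{equation}\label{GLM}
(\Phi_tu)(x)=2\big[(I-\mathcal B_x^2)^{-1}B(x+\cdot)\big](x).
\end{equation}
We use this only when $\int_{2x}^\infty|B|\le\frac12$. In that case the inverse is given by a Neumann series on $L^\infty(x,\infty)$, and the right side of \eqref{GLM} differs from $2B(2x)$ by at most $\frac23\sup_{y\ge2x}|B(y)|$.

\begin{proof}[Proof of part a)]
Choose $\chi\in C_c^\infty((-1,0))$ with $0\le\chi\le1$ and $\chi=1$ on an interval of length $\frac12$. Let
$$f_n(x)=\chi(nx)\log n,\qquad u_n=\tfrac12f_n'.$$
Then $\|u_n\|_{H^s}\ls n^{s+\frac12}\log n\to0$ for $-1\le s<-\frac12$. By the support condition, $\Gamma_n(\ka)=m_2^-(0,\ka)/m_1^-(0,\ka)$. This function is holomorphic on $\HH$ and continuous on $\overline\HH$. It tends to zero at infinity, and $|\Gamma_n|\le1$ by \eqref{form}.

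We first show that $\Gamma_n(1)$ stays away from zero. Let $\phi_n$ be the solution of \eqref{ric} with $\ka=1$, and $\eta=\phi_n-f_n$. Then
$$\eta'=-2\sinh(f_n+\eta),\qquad\eta(-\tfrac1n)=0,\qquad\Gamma_n(1)=\tanh(\tfrac12\eta(0)).$$
Wherever $\eta\ge-1$ we have $\eta'\le2\sinh1$. So if $\eta$ attains the value $-1$ in $[-\frac1n,0]$, then $\eta(0)\le-1+O(\frac1n)$. If it does not, then
$$\eta(0)\le-\tfrac1n\sinh(\log n-1)+O(\tfrac1n)=-\tfrac1{2e}+o(1).$$
Thus a subsequence of $(\Gamma_n)$ converges on $\HH$ to a holomorphic function $\Gamma\not\equiv0$. We restrict ourselves to this subsequence.

For $0\le\e\le1$ and real $\xi$ we have $\Re\omega(\e+i\xi)\ge\e(\xi^{2j}-C)$. Since $t>0$, the contour in the definition of $B_n$ can be shifted to $\Re\ka=1$. (For this device in the KdV context see \cite{Ry}.) It follows that $|B_n(y)|\le Ce^{-y}$ uniformly in $n$, and that $B_n$ converges pointwise to
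$$B(y)=\frac1{2\pi i}\int_{\Re\ka=1}\Gamma(\ka)e^{-\ka y-2\omega(\ka)t}\,d\ka.$$
Up to the factor $e^{-y}$, this is the Fourier transform of a nonzero function with at least Gaussian decay. So $B$ is real analytic and does not vanish on any half line.

Fix $x_0$ with $Ce^{-2x_0}\le\frac12$. By \eqref{GLM} and dominated convergence, $\Phi_tu_n$ converges boundedly on $[x_0,\infty)$ to the continuous function $v_\infty$ given by the right side of \eqref{GLM} with the kernel $B$. At a point $x\ge x_0$ where $|B(2x)|$ is maximal we obtain $|v_\infty(x)|\ge\frac43|B(2x)|>0$. Hence $\Phi_tu_n$ does not tend to zero in the sense of distributions.
\end{proof}

\end{document}
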